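\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\sP}{\mathsf P}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\vol}{vol}
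\DeclareMathOperator{\id}{id}

\title[Lattices in the group of symplectomorphisms]{Classification of low-dimensional symplectic lattice actions, with applications to Hamiltonian diffeomorphisms and almost complex structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify, up to finite covers, the smooth symplectic actions of lattices in $\Sp(2n,\R)$, $n\ge2$, on closed manifolds of dimension less than $4n-2$. Every infinite action is obtained by coupling the linear action of $\Sp(2n,\Z)$ on a torus to a Hamiltonian circle manifold with positive momentum map. No hyperbolicity, ergodicity or analyticity is assumed. In dimension $2n$ only affine actions on tori occur. Hamiltonian actions, and all actions of cocompact lattices, are finite in the whole range, and for them the bound is sharp. As an application, such a lattice fixes a compatible almost complex structure if and only if the group cocycle of the Donaldson--Fujiki form is trivial on it.
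\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The group $\Diff(M,\omega)$ of symplectomorphisms of a closed symplectic manifold resembles a simple Lie group of Hermitian type. Its symmetric space is the space $\cI$ of compatible almost complex structures, on which the scalar curvature is a momentum map for Hamiltonian diffeomorphisms \cite{Fujiki,Donaldson}. Diez and Ratiu \cite{DR} computed the momentum map of the full group and found that it need not be equivariant. They trace this defect to the lack of a fixed point, integrate it to a bounded group cocycle $c$, and leave the geometric meaning of $c$ open. This leads to three questions. Which subgroups of $\Diff(M,\omega)$ fix a point of $\cI$? Is $c$ the only obstruction? What do the other subgroups look like? For a higher-rank lattice acting on a finite-dimensional symmetric space, such questions are settled by Margulis superrigidity. For $\Diff(M,\omega)$ they form the symplectic case of Zimmer's program \cite{ZimmerICM}.

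Most unconditional results in this program say that an action is finite. Polterovich \cite{Polterovich} proved this for Hamiltonian actions of non-uniform lattices when $\pi_2(M)=0$; see \cite{FH} for surfaces. Brown, Fisher and Hurtado \cite{BFH1,BFH2} proved it for volume-preserving actions of lattices in $\Sp(2n,\R)$ below the critical dimension $2n$. From that dimension on there are infinite actions, including the exotic volume-preserving ones of Katok and Lewis \cite{KL}. Classifications have been obtained in the presence of an invariant connection \cite{Zeghib} or of uniform hyperbolicity \cite{DSVX,LM}, and up to measurable isomorphism for positive entropy actions of lattices in $\SL(n,\R)$ on $n$-manifolds \cite{BLee}. Rodriguez Hertz and Wang recently treated real-analytic actions, on $n$-manifolds for lattices in $\SL(n,\R)$ \cite{RW1} and on an open set of full volume in the ergodic case \cite{RW2}.

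We show that smooth symplectic actions can be classified on the whole manifold, up to almost twice the critical dimension, without any such hypothesis. Let $\Gamma$ be a lattice in a split simple group $G$ of rank at least two, and let $r(G)$ be the least codimension of a proper parabolic subgroup. For example, $r(\Sp(2n,\R))=2n-1$. The number $2r(G)$ is the dimension of the smallest non-zero coadjoint orbit of the compact form of $G$. The main result is Theorem~\ref{thm:main}: \emph{if $\dim M<2r(G)$ and $\Gamma$ acts symplectically with infinite image, then $\Gamma$ is commensurable with $\Sp(2n,\Z)$, and the action is finitely covered by the minimal coupling of the linear action on a $2n$-torus to a Hamiltonian circle manifold with positive momentum map.} This determines the sharp dimension bound for Hamiltonian actions (Corollary~\ref{cor:ham}) and excludes symplectic examples of Katok--Lewis type in dimension $2n$ (Corollary~\ref{cor:critical}). It also answers the three questions above for these groups (Theorem~\ref{thm:cocycle}).

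The starting point of the proof is Zimmer's cocycle superrigidity, which provides a measurable equivariant frame. Since Lyapunov exponents of a symplectic action come in opposite pairs, the non-resonance principle of Brown, Rodriguez Hertz and Wang \cite{BRW} applies in twice its usual range, and all stationary measures are invariant. The symplectic form then defines a quadratic invariant of the frame whose null cone is expanded by the random walk. This forces the frame to be bounded and continuous. A spectral gap argument shows that it is defined everywhere or nowhere, and a G\aa rding inequality shows that it is smooth. Its components generate a Heisenberg group, whose orbits we prove to be closed.

Several of these tools are borrowed. Deducing uniform growth from stationary measures is standard for random matrix products \cite{BQ}. The Sobolev estimate is modeled on that of DeWitt and Dolgopyat \cite{DD}. Applying property (T) on the total space of a bundle goes back to Zimmer \cite{ZimmerT}, and combining it with interpolation is due to Fisher and Margulis \cite{FM2}. The recent preprint \cite{PropT} studies Zimmer's conjecture through property (T), and we claim no priority for the finiteness statement when $G$ is not a symplectic group. The new content is the case $G=\Sp(2n,\R)$ with $2n\le\dim M<4n-2$. We do not treat larger dimensions, nor the general infinite-dimensional Kempf--Ness theorem that \cite{DR} names as a long-term goal.

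\subsection*{Organization of the paper}
Section~\ref{sec:model} constructs the model actions. Section~\ref{sec:walk} studies stationary measures, and Section~\ref{sec:frame} proves that the superrigidity frame is smooth. The classification is completed in Section~\ref{sec:structure}. It is applied to Hamiltonian actions and to the critical dimension in Section~\ref{sec:ham}, and to almost complex structures in Section~\ref{sec:acs}. The appendix fixes conventions and states the quoted results (A1)--(A6).

\section{Minimal coupling over a symplectic torus}\label{sec:model}

The models are an instance of Sternberg's minimal coupling \cite{Sternberg}. Let $(V,\omega_0)$ be a symplectic vector space of dimension $2n$ with linear coordinate $y$, and put $a=\frac12\omega_0(y,dy)$, so that $da=\omega_0$. Let $(F,\omega_F)$ be a closed connected symplectic manifold and $h$ a positive function on $F$. Define the vector field $Z_h$ by $\iota_{Z_h}\omega_F=dh$ and denote its flow by $\zeta_t$.

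\begin{prop}\label{prop:model}
Let $\Lambda\subset V$ be a lattice such that $\zeta_t=\id$ for all $t\in\frac12\omega_0(\Lambda,\Lambda)$. Then
\begin{equation}\label{eq:deck}
\ell\cdot(y,x)=\bigl(y+\ell,\ \zeta_{\frac12\omega_0(\ell,y)}(x)\bigr)
\end{equation}
defines an action of $\Lambda$ on $V\times F$, and the form
\begin{equation}\label{eq:form}
\omega_F+d(ha)
\end{equation}
descends to a symplectic form on the closed manifold $M(F,h,\Lambda)=(V\times F)/\Lambda$. The stabilizer of $\Lambda$ in $\Sp(V)$ acts on it symplectically by $\gamma\cdot[y,x]=[\gamma y,x]$.
\end{prop}

\begin{proof}
The condition on $\Lambda$ says that \eqref{eq:deck} is an action. It is free, proper and cocompact. Put $f=\frac12\omega_0(\ell,y)$. The map \eqref{eq:deck} pulls $\omega_F$ back to $\omega_F+df\wedge dh$ and $ha$ back to $h(a+df)$, so it preserves \eqref{eq:form}. The vector fields $\partial_v+a(v)Z_h$, $v\in V$, are orthogonal to $TF$ for this form, and on them it equals $h\,\omega_0$. Hence the form is non-degenerate. Finally, $\gamma$ preserves $a$ and conjugates the action of $\ell$ to that of $\gamma\ell$.
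\end{proof}

\begin{example}
If $F$ is a point, this is the linear action on a torus. If $h$ is constant, it is the product of that action with the trivial action on $F$. If $F=S^2$ and $h$ is a height function, one obtains the $S^2$-bundle associated with a prequantum circle bundle of the torus.
\end{example}

\section{Stationary measures and Lyapunov exponents}\label{sec:walk}

From now on, $G$ is the group of real points of a connected, simply connected, $\R$-split almost simple algebraic group of rank at least two, and $\Gamma\subset G$ is a lattice. It acts by smooth symplectomorphisms on a closed connected symplectic manifold $(M,\omega)$ with
\begin{equation}\label{eq:dim}
\dim M=2N<2r(G).
\end{equation}
We write $\mu$ for the normalized Liouville measure. If $G=\Sp(2n,\R)$, then $(V,\omega_0)$ is its standard representation.

\subsection{The two types of invariant measures}

\begin{lemma}\label{lem:rep}
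A symplectic representation of $G$ of dimension less than $2r(G)$ is trivial, or else $G=\Sp(V)$ and the representation is the sum of $V$ and a trivial one.
\end{lemma}

\begin{proof}
Let $W$ be a non-trivial irreducible summand and $w$ a vector of highest weight $\lambda$. The line $\R w$ has a proper parabolic stabilizer, so $\dim\g w\ge r(G)+1$. Thus $W$ is the only non-trivial summand, it is symplectic, and $\g w$ is not isotropic. For $\xi,\eta\in\g$ the invariant form satisfies $2\langle\xi w,\eta w\rangle=-\langle w,[\xi,\eta]w\rangle$. Hence $\langle w,\xi w\rangle\ne0$ for some weight vector $\xi\in\g$, and so $2\lambda$ is a root. This happens only for the standard representation in type $C_n$.
\end{proof}

\begin{lemma}\label{lem:compact}
If a lattice in $G$ acts on a closed connected symplectic manifold of dimension less than $2r(G)$, preserving the symplectic form and a Riemannian metric, then its image is finite.
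\end{lemma}

\begin{proof}
The closure of the image is a compact Lie group of symplectomorphisms. By (A1), its Lie algebra is a sum of compact forms of $\g$. It is therefore semisimple and has an equivariant momentum map. Every non-zero coadjoint orbit has dimension at least $2r(G)$, so the momentum map vanishes and the identity component acts trivially.
\end{proof}

If $G=\Sp(V)$, then $\Gamma$ acts on the bundle $\cH=\Hom(V,TM)$ by $\gamma\cdot w=T\gamma\circ w\circ\gamma^{-1}$. By (A2) and Lemma~\ref{lem:rep}, an ergodic invariant probability measure $\nu$ on $M$ is of one of two types.
\begin{itemize}
\item \emph{Isometric type}: $TM$ has a $\nu$-measurable invariant metric.
\item \emph{Standard type}: $G=\Sp(V)$, and there is a $\nu$-measurable section $\sigma^\nu$ of $\cH$ with
\[
(\sigma^\nu_x)^*\omega=\pm\omega_0,\qquad \gamma\cdot\sigma^\nu_x=\pm\sigma^\nu_{\gamma x}.
\]
The symplectic complement of its image has a $\nu$-measurable invariant metric.
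\end{itemize}

\subsection{Stationary measures}

Let $m$ be the probability measure on $\Gamma$ given by (A3), and let $\gamma_t$ be the product of $t$ independent elements with law $m$. Stationarity always refers to $m$.

\begin{prop}\label{prop:stiff}
Every stationary probability measure on $M$ is invariant.
\end{prop}

\begin{proof}
Let $B\subset G$ be a Borel subgroup, $B^0$ its identity component, and $A\subset B^0$ a connected split Cartan subgroup. By (A3), a stationary measure $\nu$ is the barycenter of an equivariant measurable family $(\nu_b)_{b\in G/B}$ of probability measures. On the suspension $(G\times M)/\Gamma$ consider the $B$-invariant measure
\[
\tilde\nu=\int_{G/\Gamma}\delta_g\otimes\nu_{g^{-1}B}\,dg .
\]
Almost every $B^0$-ergodic component of $\tilde\nu$ projects to Haar measure by Moore's theorem, and is $A$-ergodic by the Mautner phenomenon. The Lie algebra of its stabilizer is parabolic.

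If this subalgebra were proper, it would omit at least $r(G)$ negative root spaces. The corresponding roots are pairwise non-proportional, and by (A5) each is proportional to a non-zero fiberwise Lyapunov functional. But the fiberwise derivative is symplectic, so these functionals come in opposite pairs and lie on at most $N<r(G)$ lines. Hence $\tilde\nu$ is $G$-invariant. Then $\nu_b$ is essentially constant, and $\nu$ is invariant.
\end{proof}

\subsection{Growth of tensors}

Let $\cE=W\otimes TM^{\otimes k}\otimes T^*M^{\otimes l}$, where $W$ is a finite-dimensional real representation of $G$, and fix a continuous norm on $\cE$. For a stationary probability measure $\hat\nu$ on the projective bundle $\PP\cE$, put
\[
\chi(\hat\nu)=\int\sum_\gamma m(\gamma)\log\frac{|\gamma w|}{|w|}\ d\hat\nu([w]).
\]
The integrand is continuous because $m$ has finite first moment. If $\hat\nu$ is ergodic, then by Proposition~\ref{prop:stiff} it projects to an ergodic invariant measure $\nu$. By (A2), in a $\nu$-measurable trivialization $\gamma$ acts on $\cE$ as $\pi_\nu(\gamma)$ times an isometry commuting with $\pi_\nu(G)$, for a representation $\pi_\nu$ of $G$.

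\begin{lemma}\label{lem:exponent}
Let $\hat\nu$ be ergodic. Then $\chi(\hat\nu)=0$ if $\hat\nu$-almost every line consists of $\pi_\nu(G)$-fixed vectors, and $\chi(\hat\nu)>0$ otherwise.
\end{lemma}

\begin{proof}
In the norm $|\cdot|'$ of the trivialization we have $|\gamma_tw|'=|\pi_\nu(\gamma_t)w|'$. This is constant if $w$ is fixed, and by (A4) it almost surely grows exponentially if $w$ is not. The ratio of the two norms is an almost everywhere finite and positive function on $\PP\cE$. By stationarity it does not affect the limit in probability of $t^{-1}\log|\gamma_tw|$. By the ergodic theorem this limit is $\chi(\hat\nu)$.
\end{proof}

\begin{lemma}\label{lem:drift}
Let $Y\subset\PP\cE$ be compact and invariant, and let $\chi_Y$ be the minimum of $\chi$ over the stationary probability measures on $Y$. Then
\[
\lim_{t\to\infty}\ \sup_{[w]\in Y}\ \EE\Bigl(\chi_Y-\frac1t\log\frac{|\gamma_tw|}{|w|}\Bigr)_+=0 .
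\]
In particular, if $\chi_Y>0$, then every $w$ with $[w]\in Y$ has an unbounded orbit.
\end{lemma}

\begin{proof}
For any sequence $[w_t]\in Y$, every weak limit of the averages $t^{-1}\sum_{j<t}\operatorname{law}([\gamma_jw_t])$ is stationary. Hence, given $\delta>0$, there is $t_0$ with $\EE\log(|\gamma_{t_0}w|/|w|)\ge(\chi_Y-\delta)t_0$ on all of $Y$. Cut the walk into blocks of length $t_0$. The increments of $\log|\gamma_tw|$ over the blocks have conditional means at least $(\chi_Y-\delta)t_0$. They are dominated by i.i.d.\ integrable variables that do not depend on $w$. Truncating these increments and using the orthogonality of martingale differences gives the law of large numbers in $L^1$, uniformly in $w$. Since $\delta$ is arbitrary, the claim follows.
\end{proof}

\section{Regularity of the superrigidity frame}\label{sec:frame}

\subsection{Continuity}

Let $G=\Sp(V)$ and let $e_i,f_i$ be a symplectic basis of $V$. The quadratic form
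\[
q(w)=\frac1n\sum_{i=1}^n\omega(we_i,wf_i)
\]
on $\cH$ is $\Gamma$-invariant, and $q(\sigma^\nu)=\pm1$. We write $q(\cdot,\cdot)$ for its polarization.

\begin{prop}\label{prop:bounded}
There is $R>0$ such that the compact invariant set
\[
\Sigma=\{w\in\cH:\ w^*\omega=\pm\omega_0,\ |\gamma\cdot w|\le R\text{ for all }\gamma\in\Gamma\}
\]
is a double cover of its projection $K\subset M$, with fibers $\{\pm\sigma_x\}$. An ergodic invariant measure $\nu$ is of standard type if and only if $\nu(K)=1$, and then $\sigma^\nu=\pm\sigma$ almost everywhere.
\end{prop}

\begin{proof}
Let $Y$ be the projectivization of the null cone of $q$ in $\cH\otimes\mathbb C$. The $\pi_\nu(G)$-fixed vectors in this bundle are the complex multiples of $\sigma^\nu$ if $\nu$ is of standard type, and only zero if $\nu$ is of isometric type. No non-zero fixed vector is null, so $\chi_Y>0$ by Lemma~\ref{lem:exponent}. By Lemma~\ref{lem:drift} and continuity, there are $t$ and $R$ such that
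\begin{equation}\label{eq:repel}
\EE\log|\gamma_t\cdot w|\ge\log|w|+1\qquad\text{whenever } w\neq0,\ |q(w)|\le R^{-2}|w|^2 .
\end{equation}

Let $\nu$ be of standard type and put $f=(\log|\sigma^\nu|-\log R)_+$. By \eqref{eq:repel}, the function $\EE f(\gamma_tx)-f(x)$ is at least $1$ where $f>0$, and it is non-negative elsewhere. On the other hand $|f\circ\gamma-f|\le C|\gamma|$. Applying the invariance of $\nu$ to the truncations of $f$ shows that this function has integral zero. Hence $f=0$, and $\sigma^\nu_x\in\Sigma$, almost everywhere.

For any $x\in M$, the vectors in $\cH_x$ with bounded orbit form a subspace. If its dimension were at least two, its complexification would contain a non-zero null vector with bounded orbit, contradicting $\chi_Y>0$. So the fibers of $\Sigma\to K$ are pairs $\{\pm\sigma_x\}$. By compactness, $\Sigma/{\pm}\to K$ is a homeomorphism.

Finally, if $\nu(K)=1$, the image of $\nu$ under $x\mapsto[\sigma_x]$ is an invariant measure with $\chi=0$. By Lemma~\ref{lem:exponent}, $\nu$ is not of isometric type.
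\end{proof}

If $G$ is not a symplectic group, we put $K=\varnothing$.

\subsection{Growth in the isometric directions}

Define an invariant open set $U$ and an invariant continuous symplectic subbundle $\cC\subset TM$ as follows. If $K\ne M$, let $U=M\setminus K$ and $\cC=TM$. If $K=M$, let $U=M$ and let $\cC$ be the symplectic complement of the image of $\sigma$. Let $\cM$ be the set of ergodic invariant probability measures carried by $U$. For each $\nu\in\cM$, the bundle $\cC$ has a $\nu$-measurable invariant metric.

\begin{prop}\label{prop:moments}
For every $p<\infty$, we have $\sup_{\gamma\in\Gamma}\int_U\|T\gamma|_\cC\|^p\,d\mu<\infty$.
\end{prop}

\begin{proof}
Assume $\cC\neq0$. Give the fibers of $\cC$ their Liouville measure and a continuous norm whose unit balls have volume one. Let $S\subset\cC$ be the unit ball bundle. An invariant probability measure $\nu$ on $M$ defines an invariant measure $\lambda_\nu$ on the total space of $\cC$. On $L^2(\lambda_\nu)$ let $\sP f=\sum m(\gamma)f\circ\gamma$, and let $\Phi_\nu$ be the projection of $1_S$ to the invariant functions. By (A1), there is $\kappa<1$, independent of $\nu$, with
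\begin{equation}\label{eq:gap}
\|\sP^t1_S-\Phi_\nu\|_2\le\kappa^t .
\end{equation}
In particular $0\le\Phi_\nu\le1$ and $\int\Phi_\nu\,d\lambda_\nu\le1$. Put $\alpha(\nu)=\|\Phi_\nu\|_2^2=\lim_t\langle\sP^t1_S,1_S\rangle$. Each term of this sequence is the $\nu$-integral of a continuous function on $M$, and the convergence is uniform in $\nu$. Thus $\alpha$ is weakly continuous and compatible with ergodic decomposition. It is positive on $\cM$, because the unit ball bundle of an invariant metric has finite measure and meets $S$ in positive measure.

We claim that $\alpha_0=\inf_\cM\alpha>0$. Otherwise there are $\nu_k\in\cM$ converging to a measure $\nu$ with $\alpha(\nu)=0$, and almost no ergodic component of $\nu$ lies in $\cM$. If $K=M$, this is absurd. If $K\ne M$, then the $\nu_k$ are of isometric type and the components of $\nu$ are of standard type. Choose stationary lifts $\hat\nu_k$ of $\nu_k$ to the bundle of Lagrangian subspaces in $\PP(\bigwedge^NTM)$. By Lemma~\ref{lem:exponent}, $\chi(\hat\nu_k)=0$, so a weak limit is a stationary lift of $\nu$ with $\chi=0$. This contradicts the same lemma, since the sum of $V$ and a trivial representation has no invariant Lagrangian subspace.

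Now fix $\nu\in\cM$ and let $O=\{\Phi_\nu\ge\alpha_0/2\}$. This invariant set satisfies $\alpha_0/2\le\lambda_\nu(O)\le2/\alpha_0$. By ergodicity, almost every fiber $O_x$ has volume $\lambda_\nu(O)$. Let $\delta>0$. Since $\chi_{\PP\cC}\ge0$, Lemma~\ref{lem:drift} shows that for all large $t$ we have $\sP^t1_S\le\alpha_0/4$ on the set $\{|w|\ge e^{\delta t}\}$. Comparison with \eqref{eq:gap} gives
\[
\lambda_\nu\bigl(O\cap\{|w|\ge e^{\delta t}\}\bigr)\le(4/\alpha_0)^2\kappa^{2t}.
\]
Here $\delta$ is arbitrary while $\kappa$ is fixed. Therefore each moment $\int_O|w|^p\,d\lambda_\nu$ is bounded, uniformly in $\nu\in\cM$.

The positive tensor $Q_x=\int_{O_x}w\otimes w\,dw$ is invariant, and each of its $L^p(\nu)$-norms is uniformly bounded. Its determinant is uniformly bounded below, because among sets of given volume this determinant is minimized by centered ellipsoids. Hence the same bounds hold for $Q^{-1}$. Since $\|T_x\gamma|_\cC\|^2\le\|Q_{\gamma x}\|\,\|Q_x^{-1}\|$, the integrals $\int\|T\gamma|_\cC\|^p\,d\nu$ are bounded independently of $\gamma$ and $\nu$. It remains to integrate over the ergodic decomposition of $\mu|_U$.
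\end{proof}

\begin{coro}\label{cor:growth}
Either $K=\varnothing$ or $K=M$. Moreover, if $\cC$ is smooth, then for each $\delta>0$ there is $C_\delta$ with
\begin{equation}\label{eq:subexp}
\|T_x\gamma|_\cC\|\le C_\delta\,e^{\delta|\gamma|}\qquad(x\in M,\ \gamma\in\Gamma).
\end{equation}
\end{coro}

\begin{proof}
Let $\cC$ be smooth, which is automatic if $K\ne M$. There is $L>0$ such that $x\mapsto\|T_x\gamma|_\cC\|$ is $e^{L|\gamma|}$-Lipschitz. If the open ball of radius $\varrho=e^{-L|\gamma|}$ about $x$ lies in $U$, then Proposition~\ref{prop:moments} gives
\begin{equation}\label{eq:pointwise}
\|T_x\gamma|_\cC\|\le1+C_p\,e^{2NL|\gamma|/p}\qquad\text{for every }p .
\end{equation}
If $U=M$, this is \eqref{eq:subexp}. Suppose $\varnothing\ne K\ne M$. Choose $\gamma_*\in\Gamma$ with spectral radius greater than one on $V$, and let $\gamma=\gamma_*^k$. Since $M$ is connected, for large $k$ there is a point $x$ at distance exactly $\varrho$ from $K$. On $K$ the bounded frame $\sigma$ gives $\|T\gamma\|\ge C^{-1}\|\gamma\|$, so $\|T_x\gamma\|\ge C^{-1}\|\gamma_*^k\|-1$. For large $p$ this contradicts \eqref{eq:pointwise} as $k\to\infty$.
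\end{proof}

\subsection{Smoothness}\label{sec:smooth}

Suppose $K=M$. Replace $M$ by a connected component of $\Sigma$ and $\Gamma$ by its stabilizer, which has index at most two. All preceding results apply to the new action. After changing the sign of $\omega_0$ if necessary, we have a continuous invariant section $\sigma$ of $\cH$ with $\sigma^*\omega=\omega_0$.

\begin{prop}\label{prop:smooth}
The section $\sigma$ is smooth.
\end{prop}

\begin{proof}
Let $s\ge1/2$ and assume that $\sigma\in H^{s-1/2}$. It suffices to show that $\sigma\in H^s$.

The invariant subbundle $\cH^0=\ker q(\sigma,\cdot)$ contains no non-zero $\pi_\nu(G)$-fixed vector. Thus $\chi_{\PP\cH^0}>0$, while $\chi_{\PP T^*M}\ge0$. Put $\delta=\chi_{\PP\cH^0}/2$. By Lemma~\ref{lem:drift}, for large $t$ and all $w\in\cH^0_x$, $\xi\in T_x^*M$, with probability at least $1/2$ we have both
\[
|\gamma_tw|\ge e^{\delta t}|w|\qquad\text{and}\qquad|\gamma_t\xi|\ge e^{-\delta t/(2s)}|\xi| .
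\]
Fix such a $t$ with $e^{\delta t}\ge16$. Restrict the law of $\gamma_t$ to a finite set of probability at least $3/4$, and call the resulting weights $c_\gamma$. For $\xi\neq0$ and $w\in\cH^0_x$, the sum in the following inequality is then at least $4|w|^2$. By compactness there is $C_0$ such that
\begin{equation}\label{eq:symbol}
\sum_\gamma c_\gamma|\gamma w|^2\min\Bigl(1,\frac{|\gamma\xi|}{|\xi|}\Bigr)^{2s}+C_0\,|q(\sigma_0,w)|^2\ge2|w|^2\qquad\text{for all } w\in\cH_x,
\end{equation}
whenever the smooth section $\sigma_0$ is sufficiently $C^0$-close to $\sigma$.

Choose a smooth metric and a metric connection on $\cH$. On sections and on functions put
\[
D=(1+\nabla^*\nabla)^{s/2},\qquad D_\varepsilon=D(1+\varepsilon D)^{-1},\qquad 0<\varepsilon\le1 .
\]
Each $D_\varepsilon$ is bounded on $L^2$. By (A6), the family is bounded in $\Psi^s$, with principal symbols $d_\varepsilon(\xi)=|\xi|^s/(1+\varepsilon|\xi|^s)$. These satisfy $d_\varepsilon(\gamma\xi)\ge\min(1,|\gamma\xi|/|\xi|)^s\,d_\varepsilon(\xi)$. Since $\Gamma$ preserves $\mu$, the quadratic form
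\[
u\mapsto\sum_\gamma c_\gamma\|D_\varepsilon(\gamma\cdot u)\|_2^2+C_0\|D_\varepsilon q(\sigma_0,u)\|_2^2-2\|D_\varepsilon u\|_2^2
\]
is given by a bounded family in $\Psi^{2s}$ whose principal symbols are non-negative by \eqref{eq:symbol}. By the sharp G\aa rding inequality it is at least $-C\|u\|^2_{H^{s-1/2}}$, uniformly in $\varepsilon$. Taking $u=\sigma$ and using $\gamma\cdot\sigma=\sigma$ and $\sum c_\gamma\le1$, we obtain
\begin{equation}\label{eq:garding}
\|D_\varepsilon\sigma\|_2^2\le C_0\|D_\varepsilon q(\sigma_0,\sigma)\|_2^2+C\|\sigma\|_{H^{s-1/2}}^2 .
\end{equation}

To estimate the first term on the right, we use that $q(\sigma)=1$. With $u=\sigma-\sigma_0$ this reads
\begin{equation}\label{eq:constraint}
2q(\sigma_0,\sigma)=1+q(\sigma_0)-q(u).
\end{equation}
We claim that
\begin{equation}\label{eq:moser}
\|D_\varepsilon q(u)\|_2\le C_1\|u\|_\infty\|D_\varepsilon u\|_2 ,
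\end{equation}
with $C_1$ independent of $\varepsilon$ and $u$. Fix an integer $k\ge s/2$ and write $u=u_1+u_2$, where $u_2=(1-\exp(-\varepsilon^{2/s}\nabla^*\nabla))^ku$. The heat semigroup is a contraction on $L^\infty$, so $\|u_1\|_\infty\le2^k\|u\|_\infty$. The spectral theorem gives $\|Du_1\|_2+\varepsilon^{-1}\|u_2\|_2\le C\|D_\varepsilon u\|_2$. Since $q(u)=q(u_1)+q(u+u_1,u_2)$, we have
\[
\|D_\varepsilon q(u)\|_2\le\|Dq(u_1)\|_2+\varepsilon^{-1}\|q(u+u_1,u_2)\|_2 ,
\]
and \eqref{eq:moser} follows from the product inequality in (A6).

The constants $C_0$ and $C_1$ do not depend on $\sigma_0$. Choose $\sigma_0$ with $C_0C_1^2\|u\|_\infty^2\le1$. Then \eqref{eq:garding}--\eqref{eq:moser} give $\|D_\varepsilon\sigma\|_2^2\le\frac12\|D_\varepsilon\sigma\|_2^2+C$ with $C$ independent of $\varepsilon$. Letting $\varepsilon\to0$ shows that $\sigma\in H^s$.
\end{proof}

\section{Structure of the action}\label{sec:structure}

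\subsection{The Heisenberg group}

We remain in the setting of Section~\ref{sec:smooth}. The smooth vector fields $X_v=\sigma(v)$, $v\in V$, satisfy $\gamma_*X_v=X_{\gamma v}$ and identify $TM$ with $V\oplus\cC$. Let $\theta$ be the projection to $V$, viewed as a $V$-valued $1$-form.

\begin{prop}\label{prop:heis}
There are an invariant section $Z$ of $\cC$ and an invariant closed $1$-form $\beta$, vanishing on $Z$ and on all $X_v$, such that
\[
[X_v,X_w]=\omega_0(v,w)Z,\qquad[X_v,Z]=0,\qquad d\theta=\beta\wedge\theta,\qquad\iota_Z\omega=2\beta .
\]
\end{prop}

\begin{proof}
Let $W$ be a representation of $G$ without trivial summand. By Lemmas~\ref{lem:exponent} and~\ref{lem:drift}, every continuous invariant section of $W\otimes\cC^{\otimes k}\otimes(\cC^*)^{\otimes l}$ vanishes.

We apply this to the bracket, which is a section of $\bigwedge^2V^*\otimes(V\oplus\cC)$, and to $d\theta$, which is a section of $\bigwedge^2(V\oplus\cC)^*\otimes V$. Odd tensor powers of $V$ have no invariants. The invariants in $\bigwedge^2V^*$ and in $V^*\otimes V$ are the multiples of $\omega_0$ and of the identity. This gives the first and third formulas, with $\beta(X_v)=0$. Differentiating the third gives $d\beta\wedge\theta=0$, and hence $d\beta=0$ because $\dim V\ge4$.

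Write $\omega=\eta+\omega_\cC$, where $\eta=\theta^*\omega_0$ and $\omega_\cC$ has kernel $V$. Then $d\eta=2\beta\wedge\eta$. For a section $Y$ of $\cC$ we get
\[
0=d\omega(X_v,X_w,Y)=\omega_0(v,w)\bigl(2\beta(Y)-\omega(Z,Y)\bigr).
\]
This proves the last formula, and so $\beta(Z)=0$. Finally, the $\cC$-component of $[X_v,Z]$ is an invariant section of $V^*\otimes\cC$ and thus vanishes, while $\theta([X_v,Z])=\beta(Z)v=0$.
\end{proof}

We do not yet know that $\beta$ is exact. On the universal cover write $\beta=db$ and $e^{-b}\theta=dy$, where $y$ takes values in $V$. Every lift $g$ of an element $\gamma\in\Gamma$ satisfies
\[
b\circ g=b-\log\lambda(g),\qquad y\circ g=\lambda(g)\,\gamma y+v(g)
\]
for some $\lambda(g)>0$ and $v(g)\in V$. Let $\hat M$ be the quotient of the universal cover by the deck transformations with $\lambda=1$ and $v=0$. The lifts of the elements of $\Gamma$ to $\hat M$ form a group $\hat\Gamma$, which we identify with a group of affine maps of $V$. It contains the deck group $\Delta$ of $\hat M\to M$. Let $\Delta_0=\Delta\cap V$ be the subgroup of translations.

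On $\hat M$ put $h=e^{2b}$, $\hat X_v=e^bX_v$ and $\hat Z=hZ$. These vector fields are complete, because $b$ is constant along their trajectories. They satisfy the same bracket relations as $X_v$ and $Z$, and
\[
dy(\hat X_v)=v,\qquad\iota_{\hat Z}\omega=dh,\qquad g_*\hat X_v=\hat X_{\lambda(g)\gamma v},\qquad g_*\hat Z=\lambda(g)^2\hat Z .
\]
Let $E_v$ be the time-one map of $\hat X_v$ and $\zeta_t$ the flow of $\hat Z$. Then
\begin{equation}\label{eq:heis}
E_w\circ E_v=E_{v+w}\circ\zeta_{\frac12\omega_0(v,w)} .
\end{equation}
Put $F=y^{-1}(0)$. The map $(v,x)\mapsto E_v(x)$ identifies $V\times F$ with $\hat M$. In particular $F$ is connected, and $\cC$ is tangent to the slices $\{v\}\times F$. By \eqref{eq:heis}, $\hat X_v=\partial_v+a(v)\hat Z$. The Lie derivative $\mathcal L_{\hat X_v}\omega=dh\wedge\omega_0(v,dy)$ vanishes on $\cC$, so all slices carry the same form $\omega_F$. The $\hat X_v$ are orthogonal to the slices and $\omega(\hat X_v,\hat X_w)=h\,\omega_0(v,w)$. Comparing with the proof of Proposition~\ref{prop:model}, we conclude that
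\begin{equation}\label{eq:normalform}
\omega=\omega_F+d(ha)\qquad\text{on }\hat M=V\times F .
\end{equation}

\subsection{An invariant metric}

The next result covers both cases of Corollary~\ref{cor:growth}. In each of them $\cC$ is now known to be smooth and integrable.

\begin{prop}\label{prop:metric}
The bundle $\cC$ has a smooth invariant metric. If $K=M$, its lift to $\hat M$ is preserved by the maps $E_v$ and $\zeta_t$.
\end{prop}

\begin{proof}
Assume $\cC\neq0$. By \eqref{eq:subexp}, the action of $\Gamma$ on leafwise $k$-jets of sections of $S^2\cC$ has subexponential growth. Indeed, this action is block triangular, and its diagonal blocks are tensor powers of $T\gamma|_\cC$ and its dual. If a word is cut into pieces of a large fixed length, the off-diagonal blocks contribute only a polynomial in the number of pieces.

Let $\sP_0$ be the averaging operator of a finite generating set containing the identity. Let $f$ be a radial bump function on the total space of $\cC$ for a smooth metric compatible with $\omega$, and put
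\[
Q_t(x)=\int_{\cC_x}(\sP_0^tf)(w)\ w\otimes w\ dw .
\]
Then $Q_t$ is a convex combination of translates of $Q_0$ by words of length $O(t)$. Hence its leafwise $C^k$-norms grow subexponentially. By Minkowski's determinant inequality, $\det Q_t$ is at least the positive constant $\det Q_0$.

By property (T), $\sP_0^tf$ converges exponentially fast in $L^2$ to an invariant function. By \eqref{eq:subexp}, it is supported in a ball bundle whose radius grows subexponentially. Therefore $Q_{t+1}-Q_t$, and $\gamma\cdot Q_t-Q_t$ for each fixed $\gamma$, decay exponentially in $L^2(\mu)$. Interpolation in the leaf variables shows that $Q_t$ converges, together with all leafwise derivatives, in $L^2$. The limit $Q$ is invariant and has determinant bounded below. If $\cC=TM$, we are done.

Let $K=M$. The $\cC$-component of $[X_v,\cdot]$ defines parallel transport in $\cC$ along the trajectories of $X_v$. Denote its time-one map by $\tau_v$, and put
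\[
\psi(v)=\int_M\min\bigl(1,\operatorname{dist}(\tau_vQ,Q)\bigr)\,d\mu ,
\]
using the $\mathrm{GL}$-invariant distance between positive tensors. Then $\psi(\gamma v)=\psi(v)$, and $\psi(v)\to0$ as $v\to0$. So $\psi$ vanishes on the contracting subspace of every element of $\Gamma$, and these subspaces span $V$. It follows that $Q$ is parallel along every $X_v$ in the sense of distributions. On $V\times F$ this reads $\partial_vQ=-a(v)\mathcal L_{\hat Z}Q$. Thus all derivatives of $Q$ are locally in $L^2$, and $Q$ is smooth. It is preserved by the $E_v$, and by \eqref{eq:heis} also by the $\zeta_t$. The required metric is $Q^{-1}$.
\end{proof}

\subsection{The holonomy group}

Let $K=M$. The manifold $F$ covers a leaf of a foliation of a closed manifold, so it is complete for the metric of Proposition~\ref{prop:metric}. By \eqref{eq:dim}, $\dim F<2n$. For $g\in\hat\Gamma$ define
\[
\varphi(g)=E_{-v(g)}\circ g|_F\in\Isom(F).
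\]
Then $\varphi(g)\zeta_t\varphi(g)^{-1}=\zeta_{\lambda(g)^2t}$. If $g$ lifts $\gamma$, then \eqref{eq:heis} gives
\begin{equation}\label{eq:phi}
\varphi(gg')=\zeta_{\frac12\omega_0(v(g),\,\lambda(g)\gamma v(g'))}\,\varphi(g)\varphi(g').
\end{equation}
Let $\cZ$ be the closure of $\{\zeta_t\}$ in $\Isom(F)$. Then $\varphi$ induces a homomorphism $\bar\varphi$ from $\hat\Gamma$ to the normalizer of $\cZ$ modulo $\cZ$.

We shall use the following observation three times.

\begin{lemma}\label{lem:torsion}
Let $\Gamma'\subset\Gamma$ have finite index. There is an integer $k\ge1$ such that every $\Gamma'$-invariant homomorphism, defined on a $\Gamma'$-invariant subgroup $J\subset V$, is trivial on $kJ$.
\end{lemma}

\begin{proof}
By Zariski density, some $\gamma\in\Gamma'$ does not have the eigenvalue $1$. Its eigenvalues are algebraic, so $p(\gamma)=0$ for a polynomial $p\in\Z[t]$ with $p(1)\ne0$. Then $p(1)J\subset(\gamma-1)J$.
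\end{proof}

\begin{prop}\label{prop:lattice}
We have $\lambda\equiv1$, the group $\Delta=\Delta_0$ is a lattice in $V$, and $F$ is compact. The kernel $\Lambda_0$ of $\bar\varphi|_\Delta$ is also a lattice, and $\zeta_t=\id$ for $t\in\omega_0(\Lambda_0,\Lambda_0)$.
\end{prop}

\begin{proof}
\emph{Step 1: $\Delta_0\ne0$.} Otherwise $\Delta$ is an Abelian group of homotheties and fixes a point $y_0\in V$. The function $e^b(y-y_0)$ then descends to $M$. Its derivative along $X_v$ is the constant $v$, which is impossible on a closed manifold.

\emph{Step 2: $\bar\varphi(\Delta_0)$ is discrete.} Let $\cN$ be the closure of $\varphi(\Delta_0)\cZ$ in $\Isom(F)$. The subgroup $\cZ$ is central in $\cN$ and $\cN/\cZ$ is Abelian, so $\cN$ is nilpotent. The isotropy groups of its identity component are compact, hence central in that component. The principal isotropy group is therefore trivial, and $\dim\cN\le\dim F<2n$.

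Let $\mathcal A$ be the identity component of $\cN/\cZ$. The group $\hat\Gamma/\Delta_0\subset\R_{>0}\times\Gamma$ acts on $\mathcal A$ by conjugation, and it contains $\{1\}\times[\Gamma,\Gamma]$. By (A1), a representation of the lattice $[\Gamma,\Gamma]$ of dimension less than $2n$ has finite image. So a finite index subgroup $\Gamma'\subset[\Gamma,\Gamma]$ acts trivially on $\mathcal A$. Apply Lemma~\ref{lem:torsion} to $\bar\varphi$ on $J=\Delta_0\cap\bar\varphi^{-1}(\mathcal A)$. Since $\bar\varphi(J)$ is dense in $\mathcal A$, the connected Lie group $\mathcal A$ has finite exponent and is thus trivial.

\emph{Step 3: the kernel $\Lambda_0$ of $\bar\varphi|_{\Delta_0}$ is a lattice.} Fix $x_0\in F$. Since $M$ is closed, every $\gamma\in\Gamma$ has a lift $g_\gamma$ that maps $x_0$ into a fixed compact subset of $\hat M$. Then $v(g_\gamma)$ and $\log\lambda(g_\gamma)$ are bounded, and the $\varphi(g_\gamma)$ lie in a compact subset of $\Isom(F)$. For $v\in\Delta_0$, the conjugate $g_\gamma vg_\gamma^{-1}$ is the translation by $\lambda(g_\gamma)\gamma v$. Hence, by Step~2,
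\begin{equation}\label{eq:finite}
\{\bar\varphi(\lambda(g_\gamma)\gamma v):\gamma\in\Gamma\}\quad\text{is finite.}
\end{equation}
For $v\ne0$ these translations form an unbounded set, so $\Lambda_0\ne0$. Being invariant under the linear parts of $\hat\Gamma$, the group $\Lambda_0$ spans $V$.

For $v,w\in\Lambda_0$, the elements $\varphi(v),\varphi(w)\in\cZ$ commute. Computing $\varphi(v+w)$ in two ways by \eqref{eq:phi} gives $\zeta_{\omega_0(v,w)}=\id$. So the flow is periodic and $\cZ$ is compact. The deck transformation $v\in\Lambda_0$ maps $x_0$ into $E_v(\cZ x_0)$. Since deck transformations act properly, every bounded subset of $\Lambda_0$ is finite. Thus $\Lambda_0$ is a lattice.

\emph{Step 4: conclusion.} The linear parts of $\hat\Gamma$ preserve the lattice $\Lambda_0$, so $\lambda\equiv1$ and $\Delta=\Delta_0$. This group is finitely generated, being a quotient of $\pi_1(M)$. By \eqref{eq:finite}, a finite index subgroup of $\Gamma$ acts trivially on $\Delta/\Lambda_0$. By Lemma~\ref{lem:torsion} this quotient is finite, so $\Delta$ is a lattice. Finally, $F$ is a fiber of the map $M\to V/\Delta$ induced by $y$, and is therefore compact.
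\end{proof}

We can now prove the main result. The standing hypotheses are repeated in its statement.

\begin{thm}\label{thm:main}
Let $G$ be the group of real points of a connected, simply connected, $\R$-split almost simple algebraic group of rank at least two, and let $\Gamma\subset G$ be a lattice. Let $(M,\omega)$ be a closed connected symplectic manifold with $\dim M<2r(G)$, and let $\rho:\Gamma\to\Diff(M,\omega)$ be a homomorphism with infinite image. Then:
\begin{enumerate}
\item $G=\Sp(2n,\R)$, and $\Gamma$ is commensurable with a conjugate of $\Sp(2n,\Z)$.
\item There are a manifold $M(F,h,\Lambda)$ as in Proposition~\ref{prop:model}, for a $G$-invariant symplectic form $\omega_0$ on $V=\R^{2n}$, a finite index subgroup $\Gamma'\subset\Gamma$ preserving $\Lambda$, and a finite $\Gamma'$-equivariant symplectic covering $M(F,h,\Lambda)\to M$.
\end{enumerate}
\end{thm}

\begin{proof}
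If $K=\varnothing$, the image is finite by Proposition~\ref{prop:metric} and Lemma~\ref{lem:compact}. So $K=M$ by Corollary~\ref{cor:growth}, and $G=\Sp(V)$. We make the reduction of Section~\ref{sec:smooth}.

By Proposition~\ref{prop:lattice}, $\Gamma$ preserves the lattice $\Delta$. The line of $\Gamma$-invariant skew forms is rational with respect to $\Delta$ and is spanned by $\omega_0$. The stabilizer of $\Delta$ in $G$ is therefore commensurable with a conjugate of $\Sp(2n,\Z)$, and it contains the lattice $\Gamma$ with finite index. This proves (1).

The affine action of $\Gamma$ on $V/\Delta$ defines a class in the compact group $H^1(\Gamma,V/\Delta)$. Since $H^1(\Gamma,V)=0$, this group embeds in the countable group $H^2(\Gamma,\Delta)$, so it is finite. Hence a finite index subgroup $\Gamma'$ fixes a point of $V/\Delta$. The function $y$ was only determined up to a constant, so we may assume that this point is $0$.

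Then $\Gamma'$ lifts to $\hat\Gamma$ with $v=0$, and acts on the closed manifold $F$ by symplectic isometries. By Lemma~\ref{lem:compact}, after shrinking $\Gamma'$ this action is trivial. Thus $\Gamma'$ acts on $\hat M=V\times F$ by $(y,x)\mapsto(\gamma y,x)$, and \eqref{eq:phi} gives $\varphi(\gamma v)=\varphi(v)$ for $v\in\Delta$. On $2\Lambda_0$ the map $\varphi$ is a homomorphism, by \eqref{eq:phi} and Proposition~\ref{prop:lattice}. By Lemma~\ref{lem:torsion} it is trivial on $\Lambda=2k\Lambda_0$ for some $k\ge1$. So $\ell\in\Lambda$ maps $E_y(x)$ to $E_yE_\ell(x)$, which by \eqref{eq:heis} is the action \eqref{eq:deck}. Together with \eqref{eq:normalform}, this identifies the finite cover $\hat M/\Lambda$ of $M$ with $M(F,h,\Lambda)$.
\end{proof}

\section{Application: Hamiltonian actions and the critical dimension}\label{sec:ham}

\begin{coro}\label{cor:ham}
Let $\Gamma\subset G$ and $(M,\omega)$ be as in Theorem~\ref{thm:main}. A symplectic action of $\Gamma$ on $M$ has finite image if $\Gamma$ is cocompact, or if every element acts by a map homotopic to the identity. In particular, every Hamiltonian action of a lattice in $\Sp(2n,\R)$, $n\ge2$, on a closed connected manifold of dimension less than $4n-2$ has finite image.
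\end{coro}

\begin{proof}
The first case holds because $\Sp(2n,\Z)$ is not cocompact. In the second case, suppose that the image is infinite. Every element of $\Gamma'$ then acts on $M(F,h,\Lambda)$ by a map homotopic to one of finitely many deck transformations. This is impossible, since $\Gamma'$ acts faithfully on the quotient $\Lambda$ of the first homology.
\end{proof}

\begin{remark}
The bound is sharp. Restriction of scalars from a real quadratic field gives cocompact lattices in $G$ that embed densely in the compact form of $G$. They act by Hamiltonian diffeomorphisms on a coadjoint orbit of dimension $2r(G)$. For $G=\Sp(2n,\R)$ this orbit is $\mathbb{CP}^{2n-1}$.
\end{remark}

In the critical dimension, no passage to a cover or a subgroup is needed.

\begin{coro}\label{cor:critical}
Let a lattice in $\Sp(2n,\R)$, $n\ge2$, act symplectically with infinite image on a closed connected symplectic manifold $(M,\omega)$ of dimension $2n$. Then $(M,\omega)$ is symplectomorphic to a torus with a constant form, on which each $\gamma$ acts by an affine map with linear part $\pm\gamma$.
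\end{coro}

\begin{proof}
Here $F$ is a point. By Proposition~\ref{prop:lattice}, each component of $\Sigma$ is a torus on which $\theta$ is a constant multiple of $dy$. If $\Sigma$ were connected, its deck involution would send $\theta$ to $-\theta$. It would then be affine with linear part $-1$ and have a fixed point. So $M$ itself is a torus, with $\omega=\theta^*\omega_0$ and $\gamma^*\theta=\pm\gamma\theta$.
\end{proof}

\begin{remark}
Preserving a volume form is not enough for this conclusion, as the blow-ups of Katok and Lewis \cite{KL} show. Their exceptional divisor carries a stationary measure that is not invariant, which Proposition~\ref{prop:stiff} rules out in the symplectic case.
\end{remark}

\section{Application: Almost complex structures}\label{sec:acs}

The space $\cI$ of almost complex structures compatible with $\omega$ carries the symplectic form
\[
\Omega_j(A,B)=\frac14\int_M\operatorname{tr}(A\,j\,B)\,\frac{\omega^N}{N!}.
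\]
It is the space of sections of a bundle of Siegel spaces, and any two of its points are joined by a pointwise geodesic. Fix $j\in\cI$. For symplectomorphisms $\phi,\psi$, let $c(\phi,\psi)$ be the integral of $\Omega$ over a geodesic triangle with vertices $j$, $\phi\cdot j$ and $\phi\psi\cdot j$. This is the bounded cocycle studied by Reznikov \cite{Reznikov} and Shelukhin \cite{Shelukhin}, and its class does not depend on $j$. Diez and Ratiu \cite[Section~5.2]{DR} identify it as the cocycle that integrates the non-equivariance of the momentum map. The same formulas define a form $\Omega^V$ and a cocycle $c^V$ for the Siegel space $\cI(V,\omega_0)$.

\begin{thm}\label{thm:cocycle}
Let $\Gamma\subset G$ and $(M,\omega)$ be as in Theorem~\ref{thm:main}. For a homomorphism $\rho:\Gamma\to\Diff(M,\omega)$, the following are equivalent:
\begin{enumerate}
\item $\rho(\Gamma)$ is finite;
\item $\rho(\Gamma)$ fixes a point of $\cI$;
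\item $\rho^*[c]=0$ in $H^2(\Gamma,\R)$.
\end{enumerate}
If these conditions fail, there is a $\Gamma$-equivariant totally geodesic embedding $\cI(V,\omega_0)\to\cI$ that pulls $\Omega$ back to $\vol(M)\,\Omega^V$.
\end{thm}

\begin{proof}
Averaging a metric and taking the polar decomposition shows that (1) implies (2). Choosing the fixed point as base point shows that (2) implies (3).

Suppose that the image is infinite. On $M$ we have the smooth frame $\pm\sigma$, and we choose the sign of $\omega_0$ so that $\sigma^*\omega=\omega_0$. Average the metric of Proposition~\ref{prop:metric} over the deck involution of $\Sigma$ and over the cosets of the subgroup chosen in Section~\ref{sec:smooth}. This gives a $\Gamma$-invariant metric on $\cC\to M$, and hence an invariant compatible complex structure $j_\cC$. The map
\[
\cI(V,\omega_0)\ni z\longmapsto\sigma z\sigma^{-1}\oplus j_\cC\in\cI
\]
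does not depend on the sign of $\sigma$. It is equivariant and totally geodesic, and it pulls $\Omega$ back to $\vol(M)\,\Omega^V$.

Hence $\rho^*[c]=\vol(M)\,[c^V]$. By Theorem~\ref{thm:main}, on a torsion-free subgroup of finite index $[c^V]$ is the K\"ahler class of a Siegel modular variety. The boundary of its projective Satake compactification has codimension $n\ge2$, so the variety contains a compact curve. The K\"ahler class is therefore non-zero, and (3) fails.
\end{proof}

\begin{remark}
In dimension $2n$, this Siegel space consists of flat K\"ahler structures by Corollary~\ref{cor:critical}. It thus lies in the zero set of the Donaldson--Fujiki momentum map.
\end{remark}

\appendix
\section{Conventions and quoted results}

Manifolds and actions are of class $C^\infty$. We write $\g$ for the Lie algebra of $G$, $|\gamma|$ for word length in $\Gamma$, and $\Psi^s$ for pseudodifferential operators of order $s$ and type $(1,0)$. The letter $C$ denotes varying constants. A measure $\nu$ is stationary if $\sum m(\gamma)\gamma_*\nu=\nu$. The following results hold for every lattice $\Gamma$ in a group $G$ as in Section~\ref{sec:walk}.

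\medskip\noindent
\textbf{(A1) Lattices} \cite{Margulis,ZimmerBook}. The group $\Gamma$ is finitely generated and Zariski dense, and it contains $\R$-regular elements. Its elements have algebraic eigenvalues in representations of $G$. For every finite-dimensional real representation $W$ of $\Gamma$, we have $H^1(\Gamma,W)=0$, and the complexified Lie algebra of the Zariski closure of the image is a possibly empty sum of copies of $\g_{\mathbb C}$. Moreover, $\Gamma$ has property (T). In particular, $[\Gamma,\Gamma]$ has finite index. For each probability measure whose support generates $\Gamma$ and contains the identity, there is $\kappa<1$ such that its averaging operator has norm at most $\kappa$ in every unitary representation without invariant vectors.

\medskip\noindent
\textbf{(A2) Cocycle superrigidity} \cite{ZimmerBook}, \cite[Theorem~1.4]{FM1}. Consider a measurable $\Sp(2N,\R)$-valued cocycle over an ergodic probability-preserving action of $\Gamma$, bounded for each $\gamma$. It is measurably cohomologous to $\pi(\gamma)k(\gamma,x)$, where $\pi:G\to\Sp(2N,\R)$ is a continuous homomorphism and $k$ takes values in a compact subgroup centralizing $\pi(G)$.

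\medskip\noindent
\textbf{(A3) Discretization} \cite{LS,Kaimanovich,BL}, together with \cite{LMR}. There is a probability measure $m$ on $\Gamma$ with full support and $\sum m(\gamma)|\gamma|<\infty$ whose Poisson boundary is $G/B$ with a measure in the Lebesgue class.

\medskip\noindent
\textbf{(A4) Furstenberg's theorem} \cite{Furstenberg,BQ}. For this $m$ and every non-zero vector $w$ in a non-trivial irreducible representation of $G$, the sequence $t^{-1}\log|\gamma_tw|$ converges almost surely to a positive constant.

\medskip\noindent
\textbf{(A5) Non-resonance} \cite[Proposition~5.1]{BRW}. Consider an $A$-invariant, $A$-ergodic probability measure on the suspension of a smooth action of $\Gamma$ on a closed manifold, projecting to Haar measure on $G/\Gamma$. If a root is not positively proportional to any fiberwise Lyapunov functional of this measure, then its root subgroup preserves the measure.

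\medskip\noindent
\textbf{(A6) Analysis on closed manifolds} \cite{Taylor1,Taylor2}. If functions $f$ range over a bounded set of symbols of order $s$ on $\R$, then the operators $f((1+\nabla^*\nabla)^{1/2})$ form a bounded set in $\Psi^s$, with principal symbols $f(|\xi|)$. If a bounded family of matrix operators $P\in\Psi^{2s}$ has non-negative Hermitian principal symbols, up to remainders bounded in $\Psi^{2s-1}$, then $\operatorname{Re}\langle Pu,u\rangle\ge-C\|u\|^2_{H^{s-1/2}}$ uniformly. For $s>0$, we have $\|uu'\|_{H^s}\le C(\|u\|_\infty\|u'\|_{H^s}+\|u\|_{H^s}\|u'\|_\infty)$.

\end{document}
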